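\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\ \ \ $\Box$\medskip}

\title{Cayley graphs, quasi-isometry, and the complexity of the word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every decidable language $A$ we construct two torsion-free finitely
presented groups with isomorphic Cayley graphs. The word problem of the first
is in $\PP$, and that of the second is polynomial-time equivalent to $A$. When
$A\in\NP\cap\coNP$, both groups have polynomial Dehn function. So the
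complexity of the word problem, unlike its solvability, is not a quasi-isometry
invariant of finitely presented groups. In fact, every family of
polynomial-time degrees with a common computable time bound is realized within
one quasi-isometry class.
\end{abstract}

\section{Introduction}

The large-scale geometry of a finitely presented group says a good deal about
its word problem. The growth type of the Dehn function is a quasi-isometry
invariant \cite{Al}, and the word problem is solvable iff the Dehn function is
computable. Hence solvability of the word problem is a quasi-isometry invariant
of finitely presented groups. Some complexity bounds are geometric too. For
example, a polynomial Dehn function puts the word problem in $\NP$; see
\cite{BORS} for a converse, up to embedding, and \cite{Sa} for a survey.
Moreover, the complexity of the word problem does not depend on the finite
generating set \cite{MO}, and it is shared by commensurable groups.

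This raises the question whether the complexity itself is geometric:
{\it If two finitely presented groups are quasi-isometric, and one has its word
problem in $\PP$, does the other?}

It has long been known that the Dehn function can greatly overestimate the
complexity \cite{MO,CMO}. Kharlampovich, Myasnikov and Sapir \cite{KMS} even
found residually finite groups with word problem in $\PP$ and with Dehn
function above any prescribed computable function. These results show that one
particular invariant does not measure complexity, but they do not compare two
groups that have the same geometry. For groups that are only finitely generated
there is a well-known negative answer by counting: the lamplighter group has
uncountably many central extensions by $\mathbb{Z}/2$, and they are all
quasi-isometric. No such argument is available for finitely presented groups,
and to our knowledge the question has remained open for them.

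We show that the answer is no, even for torsion-free groups with the same
Cayley graph. We also show that, among quasi-isometric groups with solvable
word problem, the only restriction on the complexities is a common computable
upper bound.

The proof combines two facts. First, if one adjoins to a group $K$ letters that
commute with a subgroup $L$, then the geometry of the result hardly notices a
replacement of $L$ by a subgroup of finite index. (A related exchange of a
direct product for a twisted one was used by Shepherd and Woodhouse
\cite[Section 7]{SW} to obtain quasi-isometric groups that are not
commensurable.) Second, such a replacement can turn an easy membership problem
into an arbitrarily hard one. For this we adapt the group of Aanderaa and Cohen
\cite{AC}. We store stacks with Thompson's group $F$ instead of $\mathbb{Z}$,
which keeps the Dehn function under control, and we add a central element that
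records the output of a computation. The machine that we simulate can reach its
final configuration from every configuration; machines of this kind go back to
Davis \cite{Da}, and they also play a role in \cite{KMS}.

\bigskip
\noindent{\bf Some background and notations}
\medskip

Languages are subsets of $\{0,1\}^*$, and $\WP(G)$ is the word problem of $G$.
We write $\le_m$ and $\le_T$ for polynomial-time many-to-one and Turing
reducibility. We say that $\WP(G)$ {\it has the complexity of} $A$ iff
$A\le_m\WP(G)\le_T A$. Cayley graphs are undirected and unlabeled, and are
taken over finite generating sets. The Dehn function of $G$ is denoted by
$\delta_G$. By \cite{Al}, a finitely generated group $H$ that is
quasi-isometric to a finitely presented group $G$ is finitely presented, and
for some constant $\alpha$,
\begin{equation}\label{alonso}
 \delta_H(n)\le \alpha\,\delta_G(\alpha n+\alpha)+\alpha n+\alpha .
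\end{equation}
The {\it distortion} $d(n)$ of a finitely generated subgroup $L\le K$ is the
largest word length in $L$ of an element of $L$ that has length $\le n$ in $K$.
The free group on a set $Y$ is denoted by $\Phi(Y)$.

Consider an HNN extension of a group $B$, with stable letters $r_\rho$ and
isomorphisms $\varphi_\rho:B_\rho\to B'_\rho$, so that
$r_\rho b r_\rho^{-1}=\varphi_\rho(b)$ for $b\in B_\rho$. An expression
$b_0r_{\rho_1}^{\epsilon_1}b_1\cdots r_{\rho_m}^{\epsilon_m}b_m$, with
{\it coefficients} $b_i\in B$ and $\epsilon_i=\pm1$, is {\it reduced} iff it
contains no {\it pinch}, i.e., no $r_\rho br_\rho^{-1}$ with $b\in B_\rho$ and
no $r_\rho^{-1}br_\rho$ with $b\in B'_\rho$. We use Britton's lemma
\cite[Chapter IV]{LS} as follows. Two reduced expressions for the same element
have the same sequence of stable letters. If this sequence is not empty, their
first coefficients lie in the same left coset of $B'_{\rho_1}$ (when
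$\epsilon_1=1$) or of $B_{\rho_1}$ (when $\epsilon_1=-1$).

Let $D$ be the set of dyadic rationals in the open interval $(0,1)$. For
$u=i/2^j\in D$ with $i$ odd, let $\|u\|=j$. A {\it standard interval} of depth
$j$ is an interval $[i/2^j,(i+1)/2^j]\subseteq[0,1]$. A {\it table} is a pair
of subdivisions of $[0,1]$ into the same number of standard intervals. It
describes the increasing map that sends the intervals of the first subdivision
affinely onto those of the second. These maps form Thompson's group $F$. For
$g\in F$, let $\|g\|+1$ be the least number of intervals in a table of $g$.
We need the following standard facts \cite{CFP,BCS}.

\smallskip
\noindent (F1) $F$ is torsion-free and finitely presented, and its Dehn function
is quadratic \cite{Gu}.

\smallskip
\noindent (F2) $\|gh\|\le\|g\|+\|h\|$ and $\|g(u)\|\le\|g\|+\|u\|$. Products,
inverses, values and smallest tables are computable in polynomial time. So is a
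word of length $O(\|g\|)$ that represents $g$.

\smallskip
\noindent (F3) For $u\in D$ one can find, in polynomial time, $g\in F$ with
$g(\frac12)=u$ and $\|g\|\le\|u\|$. (Indeed, $u$ is a cut point of a subdivision
into $\|u\|+1$ standard intervals.)

\smallskip
\noindent (F4) Let $\lambda$ be the increasing affine map from $[0,1]$ onto a
standard interval $J$ of depth $j$. Let $g^\lambda$ be $\lambda g\lambda^{-1}$
on $J$, and the identity elsewhere. Then $g\mapsto g^\lambda$ is an isomorphism
from $F$ onto the subgroup of elements supported in $J$. We have
$\|g\|\le\|g^\lambda\|\le\|g\|+j$ and $\|\lambda(u)\|=\|u\|+j$.

\smallskip
By (F2) and (F4), the stabilizer of $\frac12$ is a copy of $F\times F$ with
linear distortion in $F$.

\bigskip
\noindent{\large\bf Main results}

\begin{thm}\label{main1}
For every decidable language $A$ there are torsion-free finitely presented
groups $G$ and $H$ with isomorphic Cayley graphs, such that $\WP(G)\in\PP$ and
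$\WP(H)$ has the complexity of $A$.

If $A\in\NP\cap\coNP$, then $G$ and $H$ can be chosen with polynomially bounded
Dehn functions.
\end{thm}

\begin{thm}\label{main2}
For a family $\mathcal A$ of languages the following are equivalent.

\noindent{\bf (1)} There is a computable function $T$ with
$\mathcal A\subseteq\mathsf{DTIME}(T)$.

\noindent{\bf (2)} Some quasi-isometry class of finitely presented groups with
solvable word problem contains, for each $A\in\mathcal A$, a group whose word
problem has the complexity of $A$.

The groups in {\rm (2)} can be chosen torsion-free and pairwise bi-Lipschitz
equivalent.
\end{thm}

For example, one quasi-isometry class realizes the complexity of every language
in $\mathsf{EXPTIME}$.

\begin{cor}\label{main3}
{\bf (1)} Let $\mathcal C\supseteq\PP$ be a class of languages closed under
$\le_m$. If having word problem in $\mathcal C$ is a quasi-isometry invariant
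of finitely presented groups, then $\mathcal C$ contains every decidable
language.

\noindent{\bf (2)} Among groups with polynomially bounded Dehn function,
quasi-isometry invariance of having word problem in $\PP$ implies
$\PP=\NP\cap\coNP$, and is implied by $\PP=\NP$.
\end{cor}

Part (1) is unconditional. It rules out $\PP$, $\NP$, $\coNP$,
$\mathsf{PSPACE}$, $\mathsf{EXPTIME}$, and the primitive recursive languages.
By \cite{BORS}, it follows that embeddability into a finitely presented group
with polynomial Dehn function is not a quasi-isometry invariant either.

\bigskip
\noindent{\large\bf Overview of the paper}
\medskip

\noindent$\bullet$ {\bf Step 1} (Section 2): Let $L'$ have index $N$ in
$L\le K$. Adjoining one letter that commutes with $L'$ yields the same Cayley
graph as adjoining $N$ letters that commute with $L$. The two word problems
amount to membership in $L'$ and in $L$, respectively.

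\smallskip
\noindent$\bullet$ {\bf Step 2} (Section 3): For a computable function $f$ we
build a stack machine with weighted rules. Every configuration leads to the
final one, and the total weight spent on the way is determined by the
configuration. For a configuration with input $x$ it is $f(x)$.

\smallskip
\noindent$\bullet$ {\bf Step 3} (Section 4): The machine yields a finitely
presented group $K$, a finitely generated subgroup $L$, and a homomorphism
$\chi:L\to\mathbb Z$ that records the total weight.

\smallskip
\noindent$\bullet$ {\bf Step 4} (Section 5): Membership in $L$ is in $\PP$,
whereas membership in $\chi^{-1}(N\mathbb Z)$ is as hard as computing $f$
modulo $N$. We also bound the Dehn function of $K$ and the distortion of $L$.

\smallskip
\noindent$\bullet$ {\bf Step 5} (Section 6): Suitable choices of $f$ and $N$
give the main results.

\section{Commutation with commensurable subgroups}

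In this section $K$ is any finitely presented group, $\Delta$ is a finite
generating set of $K$, and $L$ is a finitely generated subgroup. For $N\ge1$
let $[N]=\{1,\dots,N\}$, and consider the HNN extension
\[
 E(K,L,N)=\langle K,\,k_1,\dots,k_N \ :\ k_j\ell=\ell k_j\ \
 (\ell\in L,\ j\in[N])\rangle .
\]
It is finitely presented, and it is torsion-free if $K$ is. The element
$gk_jg^{-1}$ depends only on $j$ and on the coset $gL$. Sending it to the free
generator $[gL,j]$ gives an isomorphism
\begin{equation}\label{semi}
 E(K,L,N)\ \cong\ \Phi(K/L\times[N])\rtimes K ,
\end{equation}
where $K$ permutes the cosets by left multiplication; the inverse homomorphism
is the obvious one. We write the elements of (\ref{semi}) as pairs
$(\omega,g)$, standing for $\omega g$.

The first lemma is the classical reduction of membership to commutation.

\begin{lem}\label{comm}
Let $E=E(K,L,N)$.

\noindent{\bf (1)} Membership in $L$ is $\le_m$-reducible to $\WP(E)$. If
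$\WP(K)\in\PP$, then $\WP(E)$ is $\le_T$-reducible to membership in $L$.

\noindent{\bf (2)} If $d$ is the distortion of $L$ in $K$, then for some
constant $\alpha$,
\[ \delta_E(n)\le (n+1)\,\big(2\,\delta_K(n+\alpha\, d(n))+d(n)\big). \]
\end{lem}
\pf By Britton's lemma, $g\in K$ commutes with $k_1$ iff $g\in L$. Conversely,
let $w$ be a word of length $n$ over the generators of $E$. As long as $w$ has
a subword $k_j^{\pm1}uk_j^{\mp1}$, where $u$ is a word over $\Delta^{\pm1}$
that represents an element of $L$, we delete these two stable letters. When no
deletion is possible, $w=1$ iff no stable letter is left and the remaining word
is trivial in $K$. This proves (1).

A deletion can be carried out with relators. We replace $u$ by a word of length
$\le d(n)$ over the generators of $L$, move $k_j^{\pm1}$ across that word, and
change the word back to $u$. This costs at most
$2\delta_K(n+\alpha d(n))+d(n)$ relators. There are fewer than $n$ deletions,
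and the remaining word has area $\le\delta_K(n)$. \eop

\begin{pro}\label{samegraph}
If $L'$ is a subgroup of index $N$ in $L$, then $E(K,L',1)$ and $E(K,L,N)$ have
isomorphic Cayley graphs.
\end{pro}
\pf Let $\ell_1,\dots,\ell_N$ represent the left cosets of $L'$ in $L$, and let
$k$ be the stable letter of $E(K,L',1)=\Phi(K/L')\rtimes K$. We generate this
group by $\Delta\cup\{\ell_jk\ell_j^{-1}:j\in[N]\}$. The neighbors of
$(\omega,g)$ are then
\[ (\omega,gs^{\pm1})\ \ (s\in\Delta)\qquad\text{and}\qquad
   (\omega\,[g\ell_jL']^{\pm1},\,g)\ \ (j\in[N]). \]
Here the $g\ell_jL'$ are exactly the $N$ cosets of $L'$ contained in $gL$. In
$E(K,L,N)$, generated by $\Delta\cup\{k_1,\dots,k_N\}$, the neighbors of
$(\omega,g)$ are
\[ (\omega,gs^{\pm1})\ \ (s\in\Delta)\qquad\text{and}\qquad
   (\omega\,[gL,j]^{\pm1},\,g)\ \ (j\in[N]). \]
Choose a bijection $\beta:K/L'\to K/L\times[N]$ that maps the cosets contained
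in $gL$ onto $\{gL\}\times[N]$, for each coset $gL$. Extend $\beta$ to an
isomorphism of the free groups. Then $(\omega,g)\mapsto(\beta(\omega),g)$ is an
isomorphism of the two graphs. \eop

\begin{pro}\label{bilip}
For all $N\ge2$, the groups $E(K,L,N)$ and $E(K,L,2)$ are bi-Lipschitz
equivalent.
\end{pro}
\pf Regular trees of finite valence $\ge3$ are bi-Lipschitz equivalent
\cite{Pa}. So there is a bijection $\sigma:\Phi([N])\to\Phi([2])$ such that
$\sigma$ and $\sigma^{-1}$ are $\alpha$-Lipschitz for some $\alpha\ge1$. After
a translation we have $\sigma(1)=1$. The group $\Phi(K/L\times[N])$ is a free
product of copies of $\Phi([N])$, one for each coset $gL$. Applying $\sigma$ to
each syllable of the free product normal form defines a bijection $\hat\sigma$
onto $\Phi(K/L\times[2])$.

The bijection $(\omega,g)\mapsto(\hat\sigma(\omega),g)$ preserves the edges
given by $\Delta$. Consider an edge from $(\omega,g)$ to $(\omega[gL,j],g)$.
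Write $\omega=\omega_0v$, where $v$ is a possibly trivial element of the free
factor indexed by $gL$, and $\omega_0$ does not end in a syllable from that
factor. The images of the two ends of the edge are
$(\hat\sigma(\omega_0)\sigma(v),g)$ and
$(\hat\sigma(\omega_0)\sigma(v[gL,j]),g)$, which are at distance $\le\alpha$.
The same argument applies to the inverse bijection. \eop

\section{A stack machine with weights}

Let $M$ be a nondeterministic Turing machine with one two-way infinite tape,
input alphabet $\{0,1\}$, one final state, and a special tape symbol $\sharp$.
For each non-final state and each scanned symbol, $M$ has two moves, numbered
$0$ and $1$, which may coincide. Let $T$ be non-decreasing with $T(n)\ge n$.
We say that $M$ {\it computes} $f:\{0,1\}^*\to\mathbb N$ {\it in time} $T$ iff
for every input $x$:

\smallskip
\noindent$\bullet$ some computation on $x$ reaches the final state within
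$T(|x|)$ steps;

\noindent$\bullet$ every computation on $x$ that reaches the final state leaves
exactly $f(x)$ symbols $\sharp$ on the tape.

\smallskip
\noindent Every total computable $f$ is computed in this sense, for some $T$.
We fix $f$, $M$ and $T$ until the end of Section 5; all implied constants may
depend on $M$.

Our stack machine has five stacks $I,I',C,U,W$, with alphabets
$\Sigma_1,\dots,\Sigma_5$. The first three alphabets are $\{0,1\}$, and the
last two are the tape alphabet of $M$. The {\it content} of stack $j$ is a word
in $\Sigma_j^*\bot$, with the top on the left; the stack is {\it empty} iff its
content is $\bot$. The state set $Q$ consists of the states of $M$ and four new
states $q_1,\dots,q_4$. A {\it configuration} is a state together with five
arbitrary contents. Its {\it size} is the total length of the contents.

A {\it rule} $\rho$ has a weight $e_\rho\in\mathbb N$ and is of the form
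\[ (q,a_1,\dots,a_5)\ \to\ (q',w_1,\dots,w_5). \]
For each $j$, either $a_j\in\Sigma_j$ and $w_j\in\Sigma_j^*$, or $a_j=\bot$ and
$w_j\in\Sigma_j^*\bot$. The rule applies in state $q$ when the top symbols are
$a_1,\dots,a_5$. It replaces each $a_j$ by $w_j$, and $q$ by $q'$. Each of the
following instructions depends only on the state and the top symbols, so it is
a finite set of rules. The state is unchanged unless we say otherwise.

\smallskip
\noindent{\it State $q_1$ (clean).} If $I',C,U,W$ are all empty, go to $q_2$.
Otherwise pop each non-empty one of these four stacks, and push the letter
popped from $I'$ (if any) onto $I$.

\smallskip
\noindent{\it State $q_2$ (guess).} If $I',U,W$ are not all empty, go to $q_1$.
Otherwise there are three options: push $0$ onto $C$, push $1$ onto $C$, or go
to $q_3$.

\smallskip
\noindent{\it State $q_3$ (copy).} If $I$ is empty, go to the initial state of
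$M$. Otherwise pop a letter from $I$ and push it onto both $I'$ and $W$.

\smallskip
\noindent{\it A state of $M$ (simulate).} If the state is final, go to $q_4$.
If it is not final and $C$ is empty, go to $q_1$. Otherwise pop a letter $i$
from $C$ and perform move $i$ of $M$. Here $U$ holds the tape to the left of
the head, $W$ holds the rest, and an empty stack is read as a blank.

\smallskip
\noindent{\it State $q_4$ (erase).} Pop every non-empty stack. The weight of
the rule is the number of symbols $\sharp$ popped. If all stacks are empty, no
rule applies; this is the {\it final configuration} $c_*$.

\smallskip
All the other rules have weight $0$. A {\it choice configuration} is one in
state $q_2$ with $I',U,W$ empty. Its {\it input} is the word $x$ whose reverse
is stored in $I$. Let $c_x$ be the choice configuration with input $x$ and with
$C$ empty. Exactly one rule applies to each configuration other than $c_*$ and
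the choice configurations.

\begin{lem}\label{potential}
There is a function $\tau$ from configurations to $\mathbb N$ with the
following properties.

\noindent{\bf (1)} $\tau(c_*)=0$, and $\tau(c)=e_\rho+\tau(c')$ whenever a rule
$\rho$ takes $c$ to $c'$.

\noindent{\bf (2)} $\tau(c_x)=f(x)$ for all $x$.

\noindent{\bf (3)} Every configuration $c$ of size $n$ can reach $c_*$ in
$O(T(n))$ steps, and $\tau(c)=O(T(n))$.

\noindent{\bf (4)} A polynomial-time algorithm, given $c$, outputs either the
number $\tau(c)$ or a word $x$ with $\tau(c)=f(x)$.
\end{lem}
\pf Let $c$ have size $n$. The {\it forced run} from $c$ follows the rules
until it first meets a choice configuration or $c_*$; it may be empty. This run
has $O(n)$ steps. Indeed, copying lasts until $I$ is empty, and it is followed
by simulation, each move of which consumes a letter of $C$. Simulation is
followed by cleaning or erasing. These take time linear in the current size,
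and end in a choice configuration and in $c_*$, respectively. Finally, a
configuration in state $q_2$ that is not a choice configuration goes to state
$q_1$ at once.

If the forced run ends in a choice configuration with input $x$, then all its
weights are $0$, and we let $\tau(c)=f(x)$. If it ends in $c_*$, we let
$\tau(c)$ be its total weight. This gives (2) and (4), and it gives (1) when
$c$ is not a choice configuration.

Now let $c$ be a choice configuration with input $x$. Pushing onto $C$ does not
change the input. After the third option, the forced run copies $x$ to $I'$ and
$W$, and simulates a computation of $M$ on $x$. If $C$ runs out first, the run
returns to $c_x$. Otherwise $M$ reaches its final state, and the run ends in
$c_*$ with total weight $f(x)$. In all cases $\tau(c')=f(x)$, which proves (1).

For (3), we follow the forced run from $c$. If it ends in a choice
configuration, we take the third option and follow the forced run again. After
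$O(n)$ steps we are in $c_*$ or in some $c_x$. Here $|x|\le n$, because the
total length of $I$ and $I'$ never grows. From $c_x$ we push the move numbers
of a computation of $M$ that reaches the final state within $T(n)$ steps, last
move first. Then the third option leads to $c_*$ in $O(T(n))$ steps. By (1),
$\tau(c)$ is the total weight of this path, and each weight is at most $2$. \eop

\section{Simulation of the machine by a group}

To each stack symbol $a$, including $\bot$, we assign a standard interval
$J_a$, in such a way that these intervals are pairwise disjoint. Let
$\lambda_a:[0,1]\to J_a$ be increasing and affine. For a word
$v=b_1\cdots b_m$ let $\lambda_v=\lambda_{b_1}\circ\cdots\circ\lambda_{b_m}$;
for the empty word this is the identity. The {\it code} of a content $s$ is
$\lambda_s(\frac12)\in D$. For a $5$-tuple $v$ of words, $\lambda_v$ acts on
$D^5$ coordinatewise.

Let $\Omega=Q\times D^5$. A configuration is coded by its state and the codes
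of its five contents. Let $\Conf\subseteq\Omega$ be the set of all these codes.
With a rule $\rho:(q,a)\to(q',w)$, where $a$ and $w$ are $5$-tuples, we
associate the sets
\[ Y_\rho=\{q\}\times\lambda_a(D^5),\qquad
   Y'_\rho=\{q'\}\times\lambda_w(D^5), \]
and the bijection $\rho:Y_\rho\to Y'_\rho$ given by
$(q,\lambda_a(u))\mapsto(q',\lambda_w(u))$.

\begin{lem}\label{coding}
The coding is injective. Membership in $\Conf$, coding, and decoding take
polynomial time. A rule $\rho$ applies to a configuration iff its code is in
$Y_\rho$, and then it acts on the code by the above bijection. Moreover,
$\rho(\Conf\cap Y_\rho)=\Conf\cap Y'_\rho$.
\end{lem}
\pf Let $s$ be a content of stack $j$, let
$v\in\Sigma_j^*\cup\Sigma_j^*\bot$, and let $u\in D$. Since the $J_a$ are
disjoint, induction on $|v|$ shows that $\lambda_v(u)$ is the code of $s$ iff
$s=vs'$ and $u=\lambda_{s'}(\frac12)$ for some word $s'$. This gives
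injectivity and the statement about applying a rule. One decodes a point by
removing the maps $\lambda_a$ one at a time, and each removal lowers
$\|\cdot\|$.

It also follows that for $v\in\Sigma_j^*$, the point $\lambda_v(u)$ is a code
for stack $j$ iff $u$ is one; and for $v\in\Sigma_j^*\bot$, it is a code iff
$u=\frac12$. The words $a_j$ and $w_j$ of a rule are of the same kind. Hence
$y\in Y_\rho$ belongs to $\Conf$ iff $\rho(y)$ does. \eop

From now on we identify configurations with their codes. The group $F^5$ acts
on $\Omega$ coordinatewise, without changing the state. We denote the free
generators of $\Phi(\Omega)$ by $t_y$ ($y\in\Omega$), and we define
\[ B=(\Phi(\Omega)\rtimes F^5)\times\langle z\rangle ,\qquad
   p\,t_y\,p^{-1}=t_{p(y)}\quad(p\in F^5), \]
where $z$ has infinite order. Let $o=(\frac12,\dots,\frac12)$. By (F3) and
(\ref{semi}), the first factor of $B$ is $E(F^5,\mathrm{Stab}(o),|Q|)$. So $B$
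is torsion-free and finitely presented; it is generated by $z$, the elements
$t_{(q,o)}$, and a finite generating set of $F^5$. By (F1) and Lemma
\ref{comm}(2), $\delta_B$ is polynomially bounded.

For a $5$-tuple $v$ of words and $p\in F^5$, let $p^v$ be obtained by applying
(F4) in each coordinate, with the map $\lambda_{v_j}$. Let
$F^{(v)}=\{p^v:p\in F^5\}$. Note that $p^v(\lambda_v(u))=\lambda_v(p(u))$.
For a rule $\rho:(q,a)\to(q',w)$ we can therefore define two subgroups of $B$,
\[ B_\rho=(\Phi(Y_\rho)\rtimes F^{(a)})\times\langle z\rangle,\qquad
   B'_\rho=(\Phi(Y'_\rho)\rtimes F^{(w)})\times\langle z\rangle, \]
and an isomorphism $\varphi_\rho:B_\rho\to B'_\rho$, by
\[ t_y\mapsto t_{\rho(y)}\,z^{e_\rho},\qquad p^a\mapsto p^w,\qquad
   z\mapsto z . \]
The group $B_\rho$ is generated by $z$, $t_{(q,\lambda_a(o))}$, and the
elements $p^a$ with $p$ in a finite generating set of $F^5$; similarly for
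$B'_\rho$. Hence the HNN extension
\[ K=\langle B,\ r_\rho\ :\ r_\rho\,b\,r_\rho^{-1}=\varphi_\rho(b)\ \
   (\rho\text{ a rule},\ b\in B_\rho)\rangle \]
is finitely presented and torsion-free, and $z$ is central in $K$. Let
\[ L_0=\langle t_{c_*},\ r_\rho\ (\rho\text{ a rule})\rangle,\qquad
   L_N=\langle L_0,z^N\rangle\quad(N\ge1),\qquad L=L_1 . \]

\begin{pro}\label{structure}
{\bf (1)} Every element of $L$ has a reduced expression whose coefficients lie
in $\Phi(\Conf)\times\langle z\rangle$. Moreover,
$L\cap B=\Phi(\Conf)\times\langle z\rangle$.

\noindent{\bf (2)} There is a homomorphism $\chi:L\to\mathbb Z$ with
$\chi(z)=1$, $\chi(r_\rho)=0$, and $\chi(t_c)=\tau(c)$ for all $c\in\Conf$.
We have $L_N=\chi^{-1}(N\mathbb Z)$, so $L_N$ has index $N$ in $L$.

\noindent{\bf (3)} If $c\in\Conf$ has size $n$, then $t_c$ has word length
$O(T(n))$ in $L$.
\end{pro}
\pf For $c\in\Conf$ let $s_c=t_cz^{-\tau(c)}$, and let $S$ be the subgroup
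generated by all the $s_c$. By Lemma \ref{potential}(1),
\begin{equation}\label{step}
 r_\rho\,s_c\,r_\rho^{-1}=s_{\rho(c)}\qquad(c\in\Conf\cap Y_\rho).
\end{equation}
Since $s_{c_*}=t_{c_*}$, Lemma \ref{potential}(3) shows that $s_c$ belongs to
$L_0$ and has length $O(T(n))$ there. Together with $\tau(c)=O(T(n))$, this
proves (3). It also shows that $L_0$ is generated by $S$ and the $r_\rho$.

The projection $\Phi(\Omega)\times\langle z\rangle\to\Phi(\Omega)$ sends the
$s_c$ to distinct free generators, so it maps $S$ isomorphically onto
$\Phi(\Conf)$. Hence $S\cap\langle z\rangle=1$. Also, $S\cap B_\rho$ is
generated by the $s_c$ with $c\in\Conf\cap Y_\rho$, and $S\cap B'_\rho$ by the
$s_c$ with $c\in\Conf\cap Y'_\rho$. By (\ref{step}) and Lemma \ref{coding},
\[ \varphi_\rho(S\cap B_\rho)=S\cap B'_\rho . \]
Thus, when we remove a pinch from an expression with coefficients in $S$, the
coefficients stay in $S$. So every element of $L_0$ has a reduced expression
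with coefficients in $S$, and $L_0\cap B=S$ by Britton's lemma. Since $z$ is
central and $S\langle z\rangle=\Phi(\Conf)\times\langle z\rangle$, we
obtain (1).

Finally, $L_0\cap\langle z\rangle=S\cap\langle z\rangle=1$. Hence
$L=L_0\times\langle z\rangle$ and $L_N=L_0\times\langle z^N\rangle$. The
projection onto the exponent of $z$ is the required $\chi$, because
$t_c=s_cz^{\tau(c)}$. \eop

\section{Complexity of the word problem and of membership}

Every $b\in B$ is uniquely of the form $\theta pz^m$, where $\theta$ is a
freely reduced word in the letters $t_y^{\pm1}$, $p\in F^5$, and
$m\in\mathbb Z$. We store the points $y$ in binary, and $p$ as five tables. Let
$\|y\|$ and $\|p\|$ be the sums of $\|\cdot\|$ over the five coordinates. Let
$\|b\|$ be $\|p\|+|m|$ plus the sum of $\|y\|$ over all the letters
$t_y^{\pm1}$ of $\theta$. Note that a configuration $c$ has size at
most $\|c\|$.

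\begin{lem}\label{short}
An element $b\in B$ has word length $O(\|b\|)$ in $B$. If $b\in B_\rho$, it has
word length $O(\|b\|)$ in $B_\rho$; similarly for $B'_\rho$. A word of length
$O(\|y\|)$ for $t_y$ can be computed from $y$ in polynomial time.
\end{lem}
\pf By (F3), $t_{(q,u)}=p\,t_{(q,o)}\,p^{-1}$ with $\|p\|\le\|u\|$. Together
with (F2) this gives the statements about $B$ and $t_y$. For $B_\rho$ we use
the isomorphism from
$(\Phi(\{q\}\times D^5)\rtimes F^5)\times\langle z\rangle$ onto $B_\rho$ given
by $t_{(q,u)}\mapsto t_{(q,\lambda_a(u))}$, $p\mapsto p^a$, $z\mapsto z$. It
maps generators to generators, and by (F4) its inverse does not increase
$\|\cdot\|$. The case of $B'_\rho$ is the same. \eop

Our algorithms start with a word of length $n$ over the generators of $K$, and
they turn each generator of $B$ in it into a coefficient. They then use three
{\it basic operations}: multiplying two adjacent coefficients; applying some
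$\varphi_\rho^{\pm1}$ to a coefficient; and splitting off a prefix of the word
$\theta$ of a coefficient. By (F2), these operations, as well as the membership
tests for $B_\rho$ and $B'_\rho$, take time polynomial in $\|\cdot\|$.

\begin{lem}\label{sizes}
After $O(n)$ basic operations the coefficients contain at most $n$ letters
$t_y^{\pm1}$ in total, each with $\|y\|=O(n^2)$. The sum of their values
$\|p\|$ is $O(n)$, and the sum of their values $|m|$ is $O(n^2)$. In
particular, every coefficient $b$ satisfies $\|b\|=O(n^3)$.
\end{lem}
\pf No operation increases the number of letters. A multiplication has the form
\[ \theta pz^m\cdot\theta'p'z^{m'}=
   \theta\,(p\theta'p^{-1})\cdot pp'\cdot z^{m+m'} . \]
By (F2) it increases neither of the two sums, and it increases each $\|y\|$ by
at most $\|p\|$. By (F4), applying $\varphi_\rho^{\pm1}$ increases $\|p\|$ and
each $\|y\|$ by $O(1)$; it increases $|m|$ by $O(n)$. Splitting increases
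nothing. So the sum of the $\|p\|$ remains $O(n)$ throughout, and the other
bounds follow. \eop

\begin{pro}\label{wpK}
A reduced expression for a word over the generators of $K$ can be computed in
polynomial time, with $O(n)$ basic operations. We have $\WP(K)\in\PP$, and
$\delta_K$ is polynomially bounded.
\end{pro}
\pf We multiply adjacent coefficients and remove pinches for as long as
possible. There are at most $n/2$ pinches to remove, so we use $O(n)$ basic
operations. By Lemma \ref{sizes} this takes polynomial time. The word is
trivial iff no stable letter remains and the only coefficient is $1$.

To bound the area of a trivial word, we follow this computation and keep every
coefficient spelled as a word of length $O(n^3)$ (Lemmas \ref{short} and
\ref{sizes}). Passing from one such spelling to another costs
$\delta_B(O(n^3))$ relators. This accounts for the multiplications. To remove a
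pinch $r_\rho br_\rho^{-1}$, we respell $b$ as a word of length $O(n^3)$ over
the generators of $B_\rho$, move $r_\rho$ across it with $O(n^3)$ relators, and
respell the result. Pinches $r_\rho^{-1}br_\rho$ are treated in the same way.
The total area is $O(n)\cdot(\delta_B(O(n^3))+O(n^3))$, which is polynomially
bounded. \eop

\begin{pro}\label{member}
There is a polynomial-time algorithm that decides whether a word of length $n$
represents an element $g$ of $L$. If it does, the algorithm writes $g$ as a
product, in some order, of at most $n$ stable letters $r_\rho^{\pm1}$, at most
$n$ elements $t_c^{\pm1}$ with $c\in\Conf$ and $\|c\|=O(n^2)$, and a power
$z^m$ with $|m|=O(n^2)$.
\end{pro}
\pf We first compute a reduced expression for $g$. If it has no stable letter,
then by Proposition \ref{structure}(1) we only need to test whether
$g\in\Phi(\Conf)\times\langle z\rangle$. Lemma \ref{coding} lets us do that.

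Otherwise the expression begins with $b_0r_\rho^\epsilon b_1$, where
$b_0=\theta pz^m$. Let $(B_*,Y)$ be $(B'_\rho,Y'_\rho)$ if $\epsilon=1$, and
$(B_\rho,Y_\rho)$ if $\epsilon=-1$. Write $\theta=\theta_1\theta_2$, where
$\theta_1$ is the longest prefix whose letters are all indexed by elements of
$\Conf$. Let $\gamma=\theta_2pz^m$, so that $b_0=\theta_1\gamma$.

\smallskip
\noindent{\sc Claim:} If $g\in L$, then $\gamma\in B_*$.

\smallskip
\noindent Proof of the Claim: Compare our expression with the one from
Proposition \ref{structure}(1). By Britton's lemma,
$b_0\in(\Phi(\Conf)\times\langle z\rangle)\,B_*$. Hence $p\in B_*$, and
$\theta=\eta_1\eta_2$ in $\Phi(\Omega)$, for reduced words
$\eta_1\in\Phi(\Conf)$ and $\eta_2\in\Phi(Y)$. The reduced word $\theta$
consists of a prefix of $\eta_1$ followed by a suffix of $\eta_2$. So
$\theta_2$ is a suffix of $\eta_2$, and $\theta_2\in\Phi(Y)$. This proves the
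Claim.

\smallskip
The algorithm rejects if $\gamma\notin B_*$. If $\gamma\in B_*$, then
$\gamma r_\rho^\epsilon=r_\rho^\epsilon\varphi_\rho^{-\epsilon}(\gamma)$. Thus
$g=\theta_1r_\rho^\epsilon g'$, where $g'$ has a reduced expression with first
coefficient $\varphi_\rho^{-\epsilon}(\gamma)\,b_1$ and with one stable letter
fewer. Since $\theta_1r_\rho^\epsilon\in L$, we have $g\in L$ iff $g'\in L$.
The algorithm records $\theta_1r_\rho^\epsilon$ and continues with $g'$.

Altogether $O(n)$ basic operations are used. The running time and the bounds on
the output follow from Lemma \ref{sizes}. \eop

In summary, we have the following.

\begin{thm}\label{summary}
Let $f$ be computed in time $T$, and let $N\ge2$. Then $G_N=E(K,L,N)$ and
$H_N=E(K,L_N,1)$ are torsion-free finitely presented groups with the following
properties.

\noindent{\bf (1)} $G_N$ and $H_N$ have isomorphic Cayley graphs, and both are
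bi-Lipschitz equivalent to $G_2$.

\noindent{\bf (2)} $\WP(G_N)\in\PP$.

\noindent{\bf (3)} $\{x: f(x)\equiv0 \bmod N\}\le_m\WP(H_N)$. Conversely,
$\WP(H_N)$ is decidable in polynomial time with an oracle for the function
$x\mapsto f(x)\bmod N$.

\noindent{\bf (4)} If $T$ is a polynomial, then the Dehn functions of $G_N$ and
$H_N$ are polynomially bounded.
\end{thm}
\pf Part (1) follows from Propositions \ref{samegraph}, \ref{bilip} and
\ref{structure}(2). Part (2) follows from Lemma \ref{comm}(1) and Propositions
\ref{wpK} and \ref{member}.

For (3), by Lemma \ref{comm}(1) it is enough to consider membership in $L_N$.
A word for $t_{c_x}$ can be computed from $x$ in polynomial time (Lemma
\ref{short}), and $\chi(t_{c_x})=f(x)$. So $t_{c_x}\in L_N$ iff $N$ divides
$f(x)$. Conversely, given a word for $g\in K$, we run the algorithm of
Proposition \ref{member}. If $g\in L$, its output expresses $\chi(g)$ as $m$
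plus a sum of at most $n$ terms $\pm\tau(c)$. By Lemma \ref{potential}(4), each
$\tau(c)$ can be found modulo $N$ in polynomial time, with at most one oracle
query. This decides whether $g\in\chi^{-1}(N\mathbb Z)=L_N$.

By Propositions \ref{member} and \ref{structure}(3), the distortion of $L$ in
$K$ is $O(n\,T(\alpha n^2))$ for some constant $\alpha$. For $G_N$, part (4)
now follows from Lemma \ref{comm}(2) and Proposition \ref{wpK}. For $H_N$ it
then follows from (\ref{alonso}). \eop

\section{Proofs of the main results}

\noindent{\bf Proof of Theorem \ref{main1}.} Let $f(x)=0$ for $x\in A$, and
$f(x)=1$ otherwise. Apply Theorem \ref{summary}, and take $G=G_2$ and $H=H_2$.
If $A\in\NP\cap\coNP$, we let $M$ guess a certificate for $x\in A$ or for
$x\notin A$. It outputs $0$ or $1$ accordingly when the certificate is correct,
and it loops forever otherwise. Then $T$ can be taken to be a polynomial, and
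Theorem \ref{summary}(4) applies. \eop

\noindent{\bf Proof of Theorem \ref{main2}.} $(1)\Rightarrow(2)$: Enumerate the
deterministic Turing machines so that each occurs infinitely often. Let $A_i$
be the set of words $x$ accepted by the $i$th machine within
$i\,T(|x|)+i$ steps. The relation $x\in A_i$ is decidable, and every language
in $\mathcal A$ is some $A_i$. Let $N_i$ be the $i$th prime. Define $f(x)$ to
be the least natural number such that for $1\le i\le|x|$,
\[ f(x)\equiv0\bmod N_i\ \text{ if }x\in A_i,\qquad
   f(x)\equiv1\bmod N_i\ \text{ if }x\notin A_i . \]
By the Chinese remainder theorem, $f$ is total and computable. For each fixed
$i$, the function $f\bmod N_i$ is the characteristic function of the complement
of $A_i$, except on the finitely many words of length $<i$. These words can be
handled by a finite table in both reductions of Theorem \ref{summary}(3). So
$\WP(H_{N_i})$ has the complexity of $A_i$. All the groups $H_{N_i}$ are
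torsion-free and bi-Lipschitz equivalent to $G_2$.

$(2)\Rightarrow(1)$: Fix a group $G$ in the class. Its Dehn function is
computable, hence so is $a(n)=n\,\delta_G(n^2)+n^2$. By (\ref{alonso}), every
$H$ in the class satisfies $\delta_H(n)\le a(n)$ for all large $n$. A word of
length $n$ is then trivial in $H$ iff it can be turned into the empty word by
at most $a(n)$ insertions of cyclic conjugates of relators and their inverses,
together with free reductions. For large $n$, once $a(n)$ has been computed,
exhaustive search decides this in time $2^{a(n)^3}$. So there is one computable
non-decreasing function $T_0$ with $\WP(H)\in\mathsf{DTIME}(T_0)$ for all $H$
in the class. Every language that is $\le_m$-reducible to one of these word
problems is in $\mathsf{DTIME}(2^n+T_0(2^n))$. \eop

\noindent{\bf Proof of Corollary \ref{main3}.} For (1), let $A$ be decidable,
and take $G$ and $H$ from Theorem \ref{main1}. Then
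$\WP(G)\in\PP\subseteq\mathcal C$. By invariance $\WP(H)\in\mathcal C$, so
$A\in\mathcal C$. The first implication in (2) follows in the same way, from
the second part of Theorem \ref{main1}. The other implication holds because a
group with polynomially bounded Dehn function has its word problem in $\NP$.
\eop

\noindent{\bf Remarks.} One graph can carry any finite number of prescribed
complexities. Given decidable languages $A_1,\dots,A_m$, let $G^{(i)}$ and
$H^{(i)}$ be the groups of Theorem \ref{main1} for $A_i$. The $m$ groups
$H^{(i)}\times\prod_{j\ne i}G^{(j)}$ have isomorphic Cayley graphs, and the
word problem of the $i$th one has the complexity of $A_i$.

A gap remains between the two implications in Corollary \ref{main3}(2). We do
not know whether a group with polynomial Dehn function and word problem in
$\PP$ can be quasi-isometric to a group with $\NP$-complete word problem.

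\end{document}
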